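\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\PER}{PER}
\DeclareMathOperator{\HAF}{HAF}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ent}{ent}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\E}{\mathbf{E}\,}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\title{Approximating Permanents and Hafnians in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $d\ge2$ and $\delta>0$. We give a deterministic fully polynomial approximation scheme for permanents and hafnians of $d$-dimensional tensors with entries in $[\delta,1]$. We also show that their logarithms lie within $\epsilon$ of a polynomial of degree $O(\ln n-\ln\epsilon)$. Both statements were known for $d=2$, and the extension of the second to $d\ge3$ answers a question of Barvinok. The results allow small complex perturbations and many zero entries; in particular, they cover perfect matchings in hypergraphs at any fixed margin above a Dirac threshold. For large complex matrices, we raise the radius of the known zero-free disc around $1$ from $0.5$ to any number below $1/\sqrt2$, which is optimal, and approximate the permanent and the hafnian there in polynomial time.
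\end{abstract}

\section{Main results: permanents}\label{sec1}

The subject of this paper is the deterministic approximation of weighted counts of perfect matchings in dense graphs and hypergraphs, together with the location of the complex zeros of these counts.

\subsection{Permanents of matrices and tensors}
A $d$-dimensional $n\times\dots\times n$ tensor $A=(a_{i_1\dots i_d})$ has \emph{permanent}
$$\PER A=\sum_{\sigma_2,\dots,\sigma_d\in S_n}\ \prod_{i=1}^n a_{i\sigma_2(i)\dots\sigma_d(i)}.$$
For $d=2$ this is the usual permanent $\per A$. It is $\#P$-hard to compute \cite{Va79}, but for non-negative matrices it has a fully polynomial randomized approximation scheme \cite{JSV04}. Deterministic polynomial time algorithms for all non-negative matrices have recently reached the factors $(1+\epsilon)^n$ \cite{DJ26} and $e^{o(n)}$ \cite{KLM26}.

More is known when the entries lie in a fixed interval $[\delta,1]$. The main theorem of Barvinok \cite{Ba17} says that $\ln\per A$ is then within $\epsilon$ of a polynomial of degree $O(\ln n-\ln\epsilon)$, which gives a quasi-polynomial algorithm. Yi \cite{Yi26} obtained a deterministic algorithm with running time $(n/\epsilon)^{O(1)}$, the exponent depending on $\delta$. It applies to real matrices with entries in $\{0\}\cup[\delta,1]$ that have at least $(1/2+\delta)n$ non-zero entries in each row and column.

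For $d\ge3$ and entries in $[\delta,1]$, scaling approximates $\PER A$ within a factor $n^{O(1)}$ \cite{BS11}. An arbitrary relative error is achieved in \cite{Ba17}, in quasi-polynomial time, only if the entries are close to each other; for $d=3$ their ratios must stay below $1+\sqrt2$. Section 9.5 of \cite{Ba17} asks whether the main theorem of that paper extends to all $d$ and $\delta$. We show that it does, for a larger class of tensors and with a polynomial running time.

A \emph{line} of a tensor is obtained by fixing all indices but one, and a \emph{slice} by fixing one index. For $0<\delta\le1/2$, we call a real tensor \emph{$\delta$-dense} if its entries lie in $[0,1]$ and, in each line, the proportion of entries that are $\ge\delta$ is at least $1/2+\delta$. Tensors with entries in $[\delta,1]$ are $\delta$-dense, and so are the matrices of \cite{Yi26}.

\begin{thm}\label{th1.1}
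For every $d\ge2$ and $0<\delta\le1/2$ there are positive constants $\tau,\gamma,c,n_0$ with the following properties. Let $\UU_n$ be the set of complex $d$-dimensional $n\times\dots\times n$ tensors within $\ell^\infty$-distance $\tau$ of some $\delta$-dense tensor, and let $0<\epsilon<1/2$.
\begin{enumerate}
\item If $n\ge n_0$, there is a polynomial $p$ in the entries, of degree at most $\gamma(\ln n-\ln\epsilon)$, such that
$$|\ln\PER A-p(A)|\le\epsilon\quad\text{for all}\quad A\in\UU_n.$$
\item There is a deterministic algorithm which, given any $n$, the number $\epsilon$ and a tensor $A\in\UU_n$ with entries in $\mathbb Q(i)$, finds a number within $\epsilon|\PER A|$ of $\PER A$. Its running time is polynomial in $1/\epsilon$ and the length $L$ of the input. For $\epsilon\ge e^{-cn}$ the running time is at most $\gamma L^{O(1)}\epsilon^{-7}$, where the exponent of $L$ is an absolute constant.
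\end{enumerate}
\end{thm}

The branch of the logarithm is the one obtained by continuation along the segment from the tensor $J$ of all 1s. It exists by the next theorem, on which Part (1) rests.

\begin{thm}\label{th1.2}
For every $d\ge2$ and $0<\delta\le1/2$ there are $\tau>0$ and $n_0$ such that $\PER Z\ne0$ whenever $n\ge n_0$ and $Z$ is a complex $n\times\dots\times n$ tensor within $\ell^\infty$-distance $\tau$ of a $\delta$-dense tensor.
\end{thm}

If $\delta$-dense tensors are replaced by tensors with all entries in $[\delta,1]$, both theorems hold with $n_0=1$.

We turn to complex matrices that are far from being real. By \cite{Ba17}, the permanent does not vanish if all entries are within $0.5$ of $1$, and it can be approximated in quasi-polynomial time in any smaller disc. Further zero-free regions were constructed by Etingof \cite{Et19}. Examples due to Barvinok and Bukh, see \cite[Section 4]{Ba17}, show that zeros occur at radius $1/\sqrt2$ for arbitrarily large $n$. The range between $0.5$ and $1/\sqrt2$ is left open there. We settle it for large matrices.

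\begin{thm}\label{th1.3}
For every $0\le\eta<1/\sqrt2$ there is $n_0$ such that $\per Z\ne0$ whenever $n\ge n_0$ and $Z=(z_{ij})$ is a complex $n\times n$ matrix with $|1-z_{ij}|\le\eta$ for all $i,j$.
\end{thm}

The condition $n\ge n_0$ is necessary here, see Section \ref{sec7}.

\begin{thm}\label{th1.4}
Let $0\le\eta<1/\sqrt2$ and let $\UU_n$ be the set of complex $n\times n$ matrices with $|1-a_{ij}|\le\eta$ for all $i,j$. Then both conclusions of Theorem \ref{th1.1} hold, with $\gamma,c,n_0$ depending only on $\eta$.
\end{thm}

\section{Main results: hafnians}\label{sec2}

The same proofs work for graphs and hypergraphs that are not $d$-partite.

\subsection{Hafnians of matrices and tensors}
Let $A$ be a symmetric $d$-dimensional tensor with indices in $[m]=\{1,\dots,m\}$, where $m=dn$. Each $d$-subset $e\subset[m]$ determines an entry $a_e$. The \emph{hafnian} of $A$ is
$$\HAF A=\sum a_{e_1}\cdots a_{e_n},$$
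summed over the unordered partitions of $[m]$ into $d$-subsets $e_1,\dots,e_n$. For $d=2$ we write $\haf A$. The results of \cite{Ba17} and \cite{Yi26} on matrices quoted above hold for $\haf A$ as well. A randomized approximation scheme for perfect matchings in all graphs was announced in \cite{Op26}.

\begin{thm}\label{th2.1}
Theorems \ref{th1.1}--\ref{th1.4} remain true for hafnians of symmetric tensors and matrices of side $dn$.
\end{thm}

The density assumption can be weakened. For $1\le\ell<d$, let $\alpha_\ell$ be the \emph{Dirac threshold}. This is the infimum of the numbers $\alpha$ with the following property: for all large $m$ divisible by $d$, a $d$-uniform hypergraph on $m$ vertices has a perfect matching provided each $\ell$-set lies in at least $\alpha\binom{m-\ell}{d-\ell}$ edges. In general its value is unknown, but $\alpha_\ell\ge\alpha_{d-1}=1/2$, see \cite{RRS09} and \cite[Section 2]{KSW24}.

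We call a hypergraph \emph{$\delta$-Dirac} if, for some $\ell$, each $\ell$-set lies in at least $(\alpha_\ell+\delta)\binom{m-\ell}{d-\ell}$ edges. A symmetric tensor with entries in $[0,1]$ is \emph{$\delta$-Dirac} if the hypergraph $\{e:a_e\ge\delta\}$ is.

\begin{thm}\label{th2.2}
For hafnians, Theorems \ref{th1.1} and \ref{th1.2} remain true with ``$\delta$-Dirac'' in place of ``$\delta$-dense''.
\end{thm}

A \emph{fractional perfect matching} of a hypergraph $\HH$ is a system of edge weights $w_e\ge0$ that sum to $1$ at each vertex. Let $\ent\HH$ be the maximum of $-\sum_ew_e\ln w_e$ over such systems. Kwan, Safavi and Wang \cite{KSW24}, extending work of Cuckler and Kahn \cite{CK09}, proved that a $\delta$-Dirac hypergraph on $dn$ vertices has $\exp(\ent\HH-(d-1)n+o(n))$ perfect matchings. For graphs, Yi \cite{Yi26} replaced $o(n)$ by $O(1)$. We obtain an asymptotic formula for every $d$.

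\begin{thm}\label{th2.3}
Let $\HH$ be a $\delta$-Dirac $d$-uniform hypergraph on $dn$ vertices, with $n\ge n_0(d,\delta)$. Let $w$ be its fractional perfect matching of maximum entropy and let $\Sigma=\sum_ew_e\one_e\one_e^T$, where $\one_e$ is the indicator vector of $e$. Then the number of perfect matchings of $\HH$ is
$$\left(1+O_{d,\delta}\!\left(\frac1n\right)\right)\frac{d}{\sqrt{\det\Sigma}}\ e^{\ent\HH-(d-1)n}.$$
\end{thm}

\section{Main results: balanced tensors}\label{sec3}

All of the above comes from one expansion, valid for suitably scaled complex tensors.

\subsection{Notation}
We treat two cases at once. In both, tensors are complex functions on $[m]^d$, and there are $N=dn$ variables $x_v$, $v\in V$.
\begin{itemize}
\item For permanents, $m=n$, $V=[d]\times[n]$ and $h(A)=\PER A/\PER J$.
\item For hafnians, $m=dn$, $V=[m]$ and $h(A)=\HAF A/\HAF J$. Tensors are symmetric unless stated otherwise, and $x_{k,i}$ means $x_i$ for every $k$.
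\end{itemize}
Tensors are multiplied and exponentiated entrywise. We write $\av F$ for the average of a function on $[m]^d$ or $[m]$, and $\av{F\mid i_k}$ for its average over a slice. The norms $\|F\|_1$, $\|F\|_2$ and the variance $\Var F=\av{|F-\av F|^2}$ refer to this average, and $\|F\|=\max|F|$. We put
$$\chi_x(i_1,\dots,i_d)=x_{1,i_1}\cdots x_{d,i_d}\qquad\text{and}\qquad P_A(x)=n\av{A\chi_x}.$$
For $U\subset V$, let $[x^U]$ denote the coefficient of $x^U=\prod_{v\in U}x_v$. Since $[x^V]e^{P_A}$ is a constant multiple of the permanent or hafnian,
\begin{equation}\label{eq:coef}
h(A)=\frac{[x^V]e^{P_A}}{[x^V]e^{P_J}}.
\end{equation}

Let $\Lambda$ be the space of tensors $\lambda=\theta_{1,i_1}+\dots+\theta_{d,i_d}$ with $\theta\in\mathbb C^V$. A perfect matching covers every vertex once, so
\begin{equation}\label{eq:scale}
h(Ae^\lambda)=e^{n\av\lambda}h(A)\quad\text{for}\quad\lambda\in\Lambda.
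\end{equation}
The orthogonal projection onto $\Lambda$ is $\Pi F=\sum_k\av{F\mid i_k}-(d-1)\av F$. It preserves slice averages and satisfies $\|\Pi F\|\le2d\|F\|$.

We call $R$ \emph{centered} if all its slice averages vanish, and then we call $B=J+R$ \emph{balanced}. For centered $R$, the polynomial $P_R$ and its gradient vanish at $\one=(1,\dots,1)$. Hence
\begin{equation}\label{eq:MQ}
P_R(\one+y)=\tfrac12y^TMy+Q(y),
\end{equation}
where $M=M(R)$ is a complex symmetric $N\times N$ matrix and $Q$ has only terms of degree at least $3$.

For $K\ge2$, a balanced tensor $B=J+R$ is \emph{$K$-regular} if $\|R\|\le K$ and
\begin{equation}\label{eq:reg}
\Re\av{R\chi_x}\le\left(1-\frac1K\right)\bigl(1-\Re\av{\chi_x}\bigr)\quad\text{whenever all }|x_v|=1.
\end{equation}
For such $x$ we have $1-\Re\av{\chi_x}=\frac12\av{|1-\chi_x|^2}$. We will see that the eigenvalues of $I+M$ then have positive real parts, and we define $\ln\det(I+M)$ as the sum of their principal logarithms.

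The letters $C,c$ denote positive constants that may change from one occurrence to the next. They, and the constants in $O(\cdot)$, depend only on $d$ and on whichever of $K,\delta,\eta$ is fixed.

\subsection{The expansion}
\begin{thm}\label{th3.1}
For every $d$ and $K$ there are $C,c,n_0$ such that the following holds for $n\ge n_0$ and every $K$-regular tensor $B=J+R$. With the functions $H_k$ defined in \eqref{eq:H} below,
\begin{equation}\label{eq:exp}
\Bigl|h(B)-\sum_{k<s}H_k(R)\Bigr|\le\left(\frac{Cs}n\right)^{s/3}+e^{-cn}\quad\text{for}\quad1\le s\le cn.
\end{equation}
Moreover, $|\ln\det(I+M)|\le C$ and
$$h(B)=\bigl(1+O(1/n)\bigr)\det(I+M)^{-1/2}.$$
In particular, $c\le|h(B)|\le C$.
\end{thm}

For doubly stochastic matrices, the determinantal term is due to McCullagh \cite{Mc14}. The use of scaling goes back to \cite{LSW00} and, for tensors, to \cite{BS11}. The closest earlier result is that of Yi \cite{Yi26}, who proved a truncation bound of the same shape as \eqref{eq:exp} for real matrices. The inverse Gamma representation, the resummation of the quadratic part through the factor $(1+\xi)e^{-\xi+\xi^2/2}$, and the choice of the cutoff in our algorithm all appear in \cite{Yi26} for $d=2$.

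Our treatment of the remainder is different. In \cite{Yi26} it is estimated inside an absolutely convergent Gaussian integral. We use the expansion only as a formal power series, so all we learn from it is that the remainder after $cn$ terms vanishes to order proportional to $n$ at $R=0$. Separately, we prove the crude bound $|h(B)|\le e^{o(n)}$ for complex regular tensors. By the Schwarz lemma, these two facts force the remainder to be exponentially small.

\bigskip
Theorem \ref{th3.1} is proved in Section \ref{sec4}. Section \ref{sec5} constructs the scalings and derives the results on zeros and Theorem \ref{th2.3}. Section \ref{sec6} derives the approximation results. Section \ref{sec7} discusses sharpness and open questions.

\section{Proof of Theorem \ref{th3.1}}\label{sec4}

We first record what regularity gives directly.

\begin{lem}\label{le4.1}
There are $\tau,r\in(0,1)$, depending only on $d$ and $K$, such that every $K$-regular $B=J+R$ has the following properties.
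\begin{enumerate}
\item If $R'$ is centered and $\|R'-tR\|\le\tau$ for some $t\in[0,1]$, then $J+R'$ is $2K$-regular.
\item We have $\Re\av{B|\mu|^2}\ge\|\mu\|_2^2/K$ for all $\mu\in\Lambda$.
\item The entries of $M$ are $O(1/n)$. For complex $t$ with $|t-1|\le r$, the Hermitian part of $I+tM$ is at least $I/(2K)$, we have $|\ln\det(I+tM)|\le C$, and the entries of $tM(I+tM)^{-1}$ are $O(1/n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The tensor $J+tR$ is $K$-regular. Let $D=R'-tR$ and let all $|x_v|=1$. Regard $x_k=x_{k,\cdot}$ as a function on $[m]$, write $x_k=\av{x_k}+y_k$, and expand $\chi_x$ into $2^d$ terms. The terms with at most one factor $y_k$ do not contribute to $\av{D\chi_x}$, since $D$ is centered. Each other term contributes at most $2^{d-2}\|D\|\max_k\Var x_k$ in absolute value. Fixing all indices except $i_k$ shows that $\Var x_k\le\av{|1-\chi_x|^2}$. Therefore
$$|\av{D\chi_x}|\le4^d\|D\|\bigl(1-\Re\av{\chi_x}\bigr),$$
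and $\tau=4^{-d}/(2K)$ will do.

(2) For real $\mu\in\Lambda$, substitute $\chi_x=e^{is\mu}$ in \eqref{eq:reg} and let the real number $s$ tend to $0$. This gives
\begin{equation}\label{eq:quad}
\Re\av{R\mu^2}\ge-(1-1/K)\av{\mu^2}.
\end{equation}
For complex $\mu$, apply this to the real and imaginary parts.

(3) Differentiating $P_R$ gives $|M_{uv}|\le d^2K/n$. Thus $M$ has bounded Frobenius norm and bounded trace. Let $\theta\in\mathbb R^V$ and let $\mu\in\Lambda$ be the corresponding tensor. Differentiating $P_R(e^{s\theta})$ twice at $s=0$, we get
$$\theta^TM\theta=n\av{R\mu^2}=n\av{R(\mu-\av\mu)^2}.$$
Since $n\Var\mu\le\sum_v\theta_v^2$, inequality \eqref{eq:quad} shows that $I+\Re M\succeq I/K$. As $M$ is symmetric, $I+\Re M$ is the Hermitian part of $I+M$. The bound on the Hermitian part of $I+tM$ follows for small $r$, and so $(I+tM)^{-1}$ has operator norm at most $2K$.

The eigenvalues $\zeta$ of $tM$ satisfy $\Re(1+\zeta)\ge1/(2K)$, so that $|\ln(1+\zeta)-\zeta|\le C|\zeta|^2$. They also satisfy $\sum|\zeta|^2\le C$ and $|\sum\zeta|\le C$. This bounds $\ln\det(I+tM)$. Finally,
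$$tM(I+tM)^{-1}=tM-t^2M(I+tM)^{-1}M,$$
and the rows and columns of $M$ have Euclidean length $O(n^{-1/2})$.
\end{proof}

The next lemma is the crude bound. It does not follow by taking absolute values, because $h(|B|)$ can be exponentially large.

\begin{lem}\label{le4.2}
For every $\alpha>0$ there is $n_0=n_0(\alpha,d,K)$ such that $|h(B)|\le e^{\alpha n}$ for all $n\ge n_0$ and all $K$-regular $B$.
\end{lem}

\begin{proof}
Fix $\beta>0$. We use the weak regularity argument of Frieze and Kannan \cite{FK99}. Given a partition of $[m]$, let $\bar B$ be obtained by averaging $B$ over each product of $d$ classes, and let $D=B-\bar B$. Suppose that
$$|\av{D\,1_{S_1\times\dots\times S_d}}|>4^{-d}\beta$$
for some sets $S_k\subset[m]$. Refining the partition by these sets increases $\|\bar B\|_2^2$ by at least $16^{-d}\beta^2$. Since $\|\bar B\|_2\le K+1$, after boundedly many refinements of the trivial partition no such sets remain. A function with values in the unit disc is a combination, with coefficients $\pm1,\pm i$, of four functions with values in $[0,1]$, and these are averages of indicators. Hence
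\begin{equation}\label{eq:cut}
|P_D(x)|\le\beta n\max_v|x_v|^d\quad\text{for all}\quad x\in\mathbb C^V.
\end{equation}

The partition splits $V$ into $q\le q(\beta,d,K)$ classes, of sizes $N_1,\dots,N_q$. The polynomial $P_{\bar B}$ depends only on the sums $X_1,\dots,X_q$ of the variables in these classes. We have
\begin{equation}\label{eq:split}
[x^V]e^{P_B}=\sum_{U\subset V}[x^U]e^{P_D}\cdot[x^{V\setminus U}]e^{P_{\bar B}}.
\end{equation}
Let $u=(u_1,\dots,u_q)$ list the sizes of the intersections of $U$ with the classes, and let $|u|=\sum u_j$. The second factor in \eqref{eq:split} depends only on $u$. It equals $\prod_j(N_j-u_j)!$ times the coefficient of $\prod_jX_j^{N_j-u_j}$ in $e^{P_{\bar B}}$. If all $|x_v|=1$, then $\Re P_B\le n$ by \eqref{eq:reg}, and so $\Re P_{\bar B}\le n+\beta n$. We apply Cauchy's estimate on the torus $|X_j|=N_j$, together with the inequality $k!\le3N(k/e)^k$ for $0\le k\le N$, and obtain
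\begin{equation}\label{eq:step}
\bigl|[x^{V\setminus U}]e^{P_{\bar B}}\bigr|\le e^{n+\beta n}\prod_j\frac{(N_j-u_j)!}{N_j^{N_j-u_j}}\le(3N)^qe^{n-N+\beta n+|u|}.
\end{equation}

Let $s_u$ be the sum of the first factors in \eqref{eq:split} over all $U$ with a given $u$. Let $\zeta_v$ be independent copies of $\zeta=2e^{i\phi}$, where $\phi$ has density $(1+\cos\phi)/2\pi$ on $[0,2\pi]$. Then $\E\zeta=1$ and $\E\zeta^k=0$ for $k\ge2$, so averaging extracts the multilinear part of a series. Substituting $x_v=t_j\zeta_v$ for $v$ in the $j$-th class, we get
$$\sum_us_ut_1^{u_1}\cdots t_q^{u_q}=\E e^{P_D(x)}.$$
Cauchy's estimate on $|t_j|=e$ and \eqref{eq:cut} give $|s_u|\le e^{-|u|}e^{(2e)^d\beta n}$. There are at most $(N+1)^q$ vectors $u$. Combining this with \eqref{eq:step},
$$\bigl|[x^V]e^{P_B}\bigr|\le\bigl(3N(N+1)\bigr)^q\,e^{(1+(2e)^d)\beta n}\,e^{n-N}.$$
The denominator in \eqref{eq:coef} is $(n!/n^n)^{d-1}$ for permanents and $(N!/N^N)/(n!/n^n)$ for hafnians. Since $k!e^k/k^k$ increases with $k$, both are at least $e^{n-N}$. It remains to choose $\beta$ small and then $n$ large.
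\end{proof}

\subsection{The formal expansion}\label{sub4.1}
For a centered tensor $R$, let
$$g(R)=\sum_{U\subset V}[x^U]e^{P_R}=\sum_{j=0}^ng_j(R),$$
where $g_j$ is homogeneous of degree $j$. A set $U$ contributing to $g_j$ has $dj$ elements, and in the permanent case it has $j$ elements in each of the $d$ parts of $V$. For such $U$, the coefficient $[x^{V\setminus U}]e^{P_J}$ equals
$$\left(\frac{(n-j)!}{n^{n-j}}\right)^{d-1}\qquad\text{or}\qquad\frac{n^{n-j}(N-dj)!}{(n-j)!\,N^{N-dj}}$$
in our two cases. Since $e^{P_B}=e^{P_R}e^{P_J}$, formula \eqref{eq:coef} gives
\begin{equation}\label{eq:omega}
h(J+R)=\sum_{j=0}^n\omega_jg_j(R),\qquad\omega_j=\prod_{k=1}^{d-1}\prod_{i=0}^{j-1}\frac n{n-i-\vartheta_k},
\end{equation}
where $\vartheta_k=0$ for permanents and $\vartheta_k=k/d$ for hafnians. For $l\le n$ define
$$\kappa_l=\sum_{j=0}^l(-1)^{l-j}\binom lj\omega_j,\qquad\text{so that}\qquad\omega_j=\sum_{l=0}^j\binom jl\kappa_l.$$

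\begin{lem}\label{le4.3}
We have $\kappa_0=1$, $\kappa_1=O(1/n)$ and $|\kappa_l|\le(Cl/n)^{l/2}$ for $1\le l\le n/(2d)$.
\end{lem}

\begin{proof}
The first two claims are immediate from \eqref{eq:omega}. Let $Y_1,\dots,Y_{d-1}$ be independent Gamma variables of shapes $\nu_k=n+1-\vartheta_k$ and scale $1$, and let $T=\prod_k(n/Y_k)$. Then $\omega_j=\E T^j$ and $\kappa_l=\E(T-1)^l$.

Put $p=dl\le n/2$. Then $\E(n/Y_k)^p\le2^p$. For real $|u|\le1/2$ we have $\E e^{u(Y_k-\nu_k)}\le e^{\nu_ku^2}$. Taking $u=\pm\frac12\sqrt{p/n}$ and using $|z|^p\le p!\,(e^z+e^{-z})$, we get $\E|1-Y_k/n|^p\le(Cp/n)^{p/2}$. Now apply H\"older's inequality to each term of
$$T-1=\sum_{k=1}^{d-1}\left(1-\frac{Y_k}n\right)\prod_{k'\le k}\frac n{Y_{k'}}.$$
Each term has at most $d$ factors, so the $L^l$-norm of $T-1$ is at most $C\sqrt{l/n}$.
\end{proof}

To expand $g$, we use $2N$ variables $\xi_v,y_v$. With $M$ and $Q$ as in \eqref{eq:MQ}, put
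$$\Gamma=M(I+M)^{-1},\qquad\psi(z)=(1+z)e^{-z+z^2/2},\qquad F(\xi,y)=e^{Q(y)}\prod_v\psi(\xi_v),$$
$$\DD=\sum_v\Bigl(\partial_{\xi_v}\partial_{y_v}-\tfrac12\partial_{y_v}^2\Bigr)+\tfrac12\sum_{u,v}\Gamma_{uv}(\partial_{\xi_u}-\partial_{y_u})(\partial_{\xi_v}-\partial_{y_v}),$$
and
$$G_s(R)=\det(I+M)^{-1/2}\,\frac{(\DD^sF)(0,0)}{s!}.$$
Only the terms of $F$ of degree $2s$ enter $G_s$. The function $G_s$ is holomorphic on the set of centered $R$ for which the spectrum of $I+M$ lies in the open right half-plane.

\begin{lem}\label{le4.4}
\begin{enumerate}
\item The function $G_s$ vanishes to order at least $s/d$ at $R=0$, and $g=\sum_{s\ge0}G_s$ as formal power series in $R$.
\item If $J+R$ is $K$-regular and $|t-1|\le r$, then $|G_0(tR)|\le C$, $G_1(tR)=0$, $|G_2(tR)|\le C/n$ and
$$|G_s(tR)|\le(Cs/n)^{s/3}\quad\text{for}\quad1\le s\le n.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each homogeneous component of $e^{P_R}$ with respect to $R$ is a polynomial in $x$, so power series in the partial derivatives may be applied to it. We have
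$$g(R)=\prod_v(1+\partial_v)\,e^{P_R(x)}\Big|_{x=0}=\prod_v(1+\partial_v)e^{-\partial_v}\,e^{P_R(\one+y)}\Big|_{y=0}.$$
Let $\Delta=\sum_v\partial_v^2$ and write $F=\sum F_{ab}\xi^ay^b$ with multi-indices $a,b$. Since $(1+z)e^{-z}=e^{-z^2/2}\psi(z)$, we obtain
\begin{equation}\label{eq:FT}
g(R)=\sum_{a,b}F_{ab}T_{ab},\qquad T_{ab}=e^{-\Delta/2}\partial^a\bigl(y^be^{y^TMy/2}\bigr)\Big|_{y=0}.
\end{equation}
At $R=0$, the coefficient $F_{ab}$ vanishes to order at least $|b|/d$, and $T_{ab}$ vanishes to order at least $(|a|-|b|)/2$. Their product therefore vanishes to order at least $\max(|a|,|b|)/d$. In particular, the sum \eqref{eq:FT} is finite in each degree.

For a standard real Gaussian vector $X$, the operator $e^{-\Delta/2}$ sends a polynomial $f(y)$ to $\E f(y+iX)$. For small $M$ and vectors $\alpha,\beta\in\mathbb C^V$, the Gaussian integral gives
\begin{align*}
\sum_{a,b}T_{ab}\frac{\alpha^a\beta^b}{a!\,b!}
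&=\E\exp\Bigl(\beta^T(\alpha+iX)+\tfrac12(\alpha+iX)^TM(\alpha+iX)\Bigr)\\
&=\det(I+M)^{-1/2}\exp\Bigl(\alpha^T\beta+\tfrac12\alpha^TM\alpha-\tfrac12(\beta+M\alpha)^T(I-\Gamma)(\beta+M\alpha)\Bigr)\\
&=\det(I+M)^{-1/2}\exp\Bigl(\alpha^T\beta-\tfrac12\beta^T\beta+\tfrac12(\alpha-\beta)^T\Gamma(\alpha-\beta)\Bigr).
\end{align*}
Here we used $(I+M)^{-1}=I-\Gamma$ and $M(I-\Gamma)=\Gamma$. Thus $T_{ab}$ is $\det(I+M)^{-1/2}$ times the value of $e^{\DD}(\xi^ay^b)$ at the origin. The terms of \eqref{eq:FT} with $|a|+|b|$ odd vanish, and those with $|a|+|b|=2s$ add up to $G_s$.

(2) Let $M,Q,F,\DD$ refer to $tR$. By Lemma \ref{le4.1}, the determinant factor is bounded and $\Gamma_{uv}=O(1/n)$. Since $F$ has no terms of degree $2$, we have $G_1=0$.

Write $f\ll f^+$ if each coefficient of $f$ is at most the corresponding coefficient of $f^+$ in absolute value. Let $\bar y=N^{-1}\sum_vy_v$. Then $P_{tR}(\one+y)\ll2Kn(1+d\bar y)^d$ and $\ln\psi(z)\ll z^3/(1-z)$. Hence
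$$F\ll F^+=\exp\Bigl(\sum_v\frac{\xi_v^3}{1-\xi_v}+Cn\frac{\bar y^3}{1-\bar y}\Bigr).$$
Let $\EE_\xi=\sum_v\partial_{\xi_v}$, $\EE_y=\sum_v\partial_{y_v}$ and $\EE=\EE_\xi+\EE_y$. The coefficients of $\DD$ are dominated by those of
$$\DD^+=\sum_v\Bigl(\partial_{\xi_v}\partial_{y_v}+\tfrac12\partial_{y_v}^2\Bigr)+\frac Cn\EE^2.$$
Consider series $f$ in $\xi$ and $\bar y$ with non-negative coefficients, a class closed under differentiation. On this class $\partial_{y_v}=\EE_y/N$, so the first sum in $\DD^+$ acts as $(\EE_\xi\EE_y+\frac12\EE_y^2)/N$. Consequently $\DD^+f\ll(C/n)\EE^2f$. Iterating,
$$|G_s(tR)|\le C\left(\frac Cn\right)^s\frac{(\EE^{2s}F^+)(0,0)}{s!}=C\left(\frac Cn\right)^s\frac{(2s)!}{s!}\,[w^{2s}]\exp\frac{Cnw^3}{1-w}.$$
For $s=2$ the last coefficient is $O(n)$. In general, evaluating the series at $w=\frac12(s/n)^{1/3}$ shows that the coefficient is at most $C^s(n/s)^{2s/3}$. Since $(2s)!/s!\le(2s)^s$, the claim follows.
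\end{proof}

We can now define the terms of the expansion:
\begin{equation}\label{eq:H}
H_k(R)=\sum_{s+l=k}\kappa_l\,[u^l]\,G_s\bigl((1+u)R\bigr).
\end{equation}
In particular, $H_0=\det(I+M)^{-1/2}$.

\subsection{Proof of Theorem \ref{th3.1}}
Let $\tau$ be as in Lemma \ref{le4.1}, and let $\Omega$ be the set of $z\in\mathbb C$ at distance less than $\tau/K$ from $[0,1]$. For $z\in\Omega$ the tensor $J+zR$ is $2K$-regular, and we apply the lemmas with $2K$ in place of $K$. The functions $H_k(zR)$ are holomorphic in $\Omega$. Lemmas \ref{le4.3} and \ref{le4.4}, with Cauchy's estimate on $|u|=r$, give
\begin{equation}\label{eq:Hbound}
|H_0|\le C,\qquad|H_1|+|H_2|\le\frac Cn,\qquad|H_k|\le\left(\frac{C_1k}n\right)^{k/3}\quad\text{for }1\le k\le\frac n{2d}
\end{equation}
throughout $\Omega$. Choose $c_1\le1/(2d)$ with $eC_1c_1\le1/8$, and let $S=\lfloor c_1n\rfloor$. Up to $k=S$, the last bound in \eqref{eq:Hbound} at least halves at each step. Consider
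$$f(z)=h(J+zR)-\sum_{k\le S}H_k(zR).$$

Let $G_{s,j}$ be the homogeneous component of $G_s$ of degree $j$. The coefficient of $z^j$ in $\sum_{k\le S}H_k(zR)$ is
$$\sum_{s+l\le S}\kappa_l\binom jlG_{s,j}(R).$$
A term of this form is zero unless $l\le j$ and $s\le dj$. So if $(d+1)j\le S$, the restriction $s+l\le S$ can be dropped, and the sum equals $\omega_jg_j(R)$ by Lemma \ref{le4.4}. By \eqref{eq:omega}, the function $f$ vanishes to order greater than $S/(d+1)$ at $0$.

Let $\phi$ map the unit disc conformally onto $\Omega$, with $\phi(0)=0$. The number $\rho=|\phi^{-1}(1)|<1$ depends only on $d$ and $K$. For any fixed $\alpha>0$ and large $n$, Lemma \ref{le4.2} and \eqref{eq:Hbound} give $|f|\le e^{\alpha n}+C$ in $\Omega$. The Schwarz lemma, applied to $f\circ\phi$, yields
$$|f(1)|\le\rho^{S/(d+1)}\bigl(e^{\alpha n}+C\bigr).$$
Taking $\alpha=c_1\ln(1/\rho)/(2d+2)$, we get $|f(1)|\le e^{-cn}$ for large $n$.

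Since $\sum_{s\le k\le S}|H_k(R)|\le2(C_1s/n)^{s/3}$, this proves \eqref{eq:exp}. The remaining claims follow from the case $s=3$, from \eqref{eq:Hbound} and from Part (3) of Lemma \ref{le4.1}. \qed

\section{Proofs of Theorems \ref{th1.2}, \ref{th1.3} and \ref{th2.3}}\label{sec5}

Write $A_t=J+t(A-J)$. We call $A$ \emph{$K$-scalable} if there is a continuous path $\lambda_t\in\Lambda$, $0\le t\le1$, such that $\lambda_0=0$, $\|\lambda_t\|\le K$ and $A_te^{\lambda_t}$ is $K$-regular for all $t$. Define $\Phi_A:\Lambda\to\Lambda$ by
$$\Phi_A(\mu)=\Pi(Ae^\mu)-J.$$
The tensor $Ae^\mu$ is balanced exactly when $\Phi_A(\mu)=0$. We first show that regular scalings are stable.

\begin{lem}\label{le5.1}
There are $r,\tau,C>0$, depending only on $d$ and $K$, with the following property. Suppose that $\lambda\in\Lambda$, $\|\lambda\|\le K$, the tensor $Ae^\lambda$ is $K$-regular and $\|A'-A\|\le\tau$. Then, in the ball $\|\mu-\lambda\|\le r$, the derivative of $\Phi_{A'}$ has an inverse of norm at most $C$, and $\Phi_{A'}$ has exactly one zero $\lambda'$. This zero depends continuously on $A'$, we have $\|\lambda'-\lambda\|\le C\|A'-A\|$, and $A'e^{\lambda'}$ is $2K$-regular.
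\end{lem}

\begin{proof}
Let $B=Ae^\lambda$. The derivative of $\Phi_A$ at $\lambda$ is $T\mu=\Pi(B\mu)$. Since $\av{\bar\mu\,T\mu}=\av{B|\mu|^2}$, Part (2) of Lemma \ref{le4.1} gives $\|\mu\|_2\le K\|T\mu\|$. Write $\mu=\av\mu+\sum_k\mu_k(i_k)$ with $\av{\mu_k}=0$. The summands are orthogonal, so $|\av\mu|$ and all $\|\mu_k\|_1$ are at most $K\|T\mu\|$. As $B$ is balanced,
$$\av{T\mu\mid i_k}=\av\mu+\mu_k(i_k)+\sum_{l\ne k}\av{B\mu_l\mid i_k}.$$
Hence $\|\mu_k\|\le C\|T\mu\|$, and so $T^{-1}$ is bounded in the maximum norm.

For small $r$ and $\tau$, the map $\mu\mapsto\mu-T^{-1}\Phi_{A'}(\mu)$ has derivative of norm at most $1/2$ in the ball. It moves the center by at most $C\|A'-A\|\le r/2$. The contraction principle gives all claims but the last, which follows from Part (1) of Lemma \ref{le4.1} after decreasing $\tau$.
\end{proof}

\begin{lem}\label{le5.2}
There is $K=K(d,\delta)$ such that every $\delta$-dense tensor is $K$-scalable, and so is every $\delta$-Dirac tensor if $n$ is large enough.
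\end{lem}

\begin{proof}
Call a position \emph{heavy} if the entry of $A$ there is at least $\delta$. In both cases, the proportion of heavy positions in each slice is at least $(1+\delta)/2$. In the Dirac case this follows by averaging, since $\alpha_\ell\ge1/2$ and $m$ is large.

\medskip\noindent\emph{Step 1: a weight on the heavy positions.}
Let $\mu=\sum_k\mu_k(i_k)\in\Lambda$ be real, with all $\av{\mu_k}=0$. We claim that there is a function $W$ on $[m]^d$, not necessarily symmetric, which is supported on the heavy positions and satisfies
\begin{equation}\label{eq:W}
0\le W\le C,\qquad\av W=1,\qquad\av{W\mu}\ge c\max_k\|\mu_k\|_1.
\end{equation}
We may assume that the maximum is attained at $k=1$. Put $\beta=\delta/(8d)$ and
$$u=1+\beta\bigl(\sgn\mu_1-\av{\sgn\mu_1}\bigr).$$
Then $\av u=1$, $|u-1|\le\delta/(4d)$ and $\av{u\mu_1}=\beta\|\mu_1\|_1$.

Suppose that $A$ is $\delta$-dense, and fix $i_3,\dots,i_d$. We look for a matrix $W(\cdot,\cdot,i_3,\dots,i_d)$, supported on the heavy positions, with entries in $[0,4/\delta]$, row averages $u$ and column averages $1$. By the max-flow min-cut theorem it exists provided that
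$$\av{u1_S}+t-1\le\frac4\delta\,e(S,T)\quad\text{for all}\quad S,T\subset[m].$$
Here $s=|S|/m$, $t=|T|/m$, and $m^2e(S,T)$ is the number of heavy positions in $S\times T$. If $s,t\le(1-\delta)/2$, the left side is negative. Otherwise, each line indexed by the smaller set has at least $\delta m/2$ heavy positions in $S\times T$. Then $e(S,T)\ge\frac\delta2\min(s,t)$, while the left side is at most $2\min(s,t)$. So the matrices exist, and together they form a function $W$ with $\av{W\mu}=\av{u\mu_1}$.

Suppose now that $A$ is $\delta$-Dirac, so that all $\mu_k$ are equal. We use the fact that random subsets inherit degree conditions, compare \cite{FK22}. Let $q$ be a large constant divisible by $d$. Sample $v_1,\dots,v_q\in[m]$ independently, with probabilities $u(i)/m$. Let $\GG$ be the event that these vertices are distinct and can be partitioned into heavy $d$-sets.

Condition on $v_1$ and on distinct values of some $\ell$ of the samples. Any $d-\ell$ of the remaining samples complete these $\ell$ vertices to a heavy $d$-set with probability at least
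$$(\alpha_\ell+\delta)\left(1-\frac\delta{4d}\right)^d-O(1/m)\ge\alpha_\ell+\frac\delta2.$$
Changing one sample changes the number of completions by at most $q^{d-\ell-1}$. By the bounded differences inequality, this number is at least $(\alpha_\ell+\delta/4)\binom{q-\ell}{d-\ell}$, except with probability $e^{-cq}$. By the definition of $\alpha_\ell$, if $q$ is large and $m$ is much larger, then
$$\Pr(\GG\mid v_1=i)\ge1-q^\ell e^{-cq}-2q^2/m\ge1-\beta/4\quad\text{for all }i.$$
Given $\GG$, take a perfect matching of the sample by heavy sets, choose one of its edges uniformly, and order it uniformly. Let $W$ be the density of the resulting element of $[m]^d$. Then $W\le2(2q)^d$. Each coordinate is a uniformly random member of the sample, so it has density $u(i)\Pr(\GG\mid v_1=i)/\Pr(\GG)$. Hence $\av{W\mu}\ge d(\beta-\beta/2)\|\mu_1\|_1$, and \eqref{eq:W} holds.

\medskip\noindent\emph{Step 2: a bounded scaling.}
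Consider $f(\mu)=\av{Ae^\mu}$ on the real $\mu\in\Lambda$ with $\av\mu=0$. By \eqref{eq:W} and Jensen's inequality,
$$f(\mu)\ge c\av{We^\mu}\ge c\exp\bigl(c\max_k\|\mu_k\|_1\bigr).$$
Also by \eqref{eq:W}, no non-zero $\mu$ vanishes at all heavy positions, so $f$ is strictly convex. Thus $f$ has a unique minimum point $\mu$. Since $f(0)\le1$, we have $c\le f(\mu)\le1$ and $\|\mu_k\|_1\le C$. At the minimum, all slice averages of $Ae^\mu$ equal $f(\mu)$, that is,
$$f(\mu)\,e^{-\mu_k(i_k)}=\av{Ae^{\mu-\mu_k}\mid i_k}.$$
By Jensen's inequality on the heavy positions of the slice, the right side is at least $\frac\delta2\exp(-2\sum_l\|\mu_l\|_1)$. Hence $\mu_k\le C$ for all $k$. The right side is then at most $C$, and so $\mu_k\ge-C$.

Put $\lambda=\mu-\ln f(\mu)$. Then $\|\lambda\|\le C$, and $B=Ae^\lambda=J+R$ is balanced. Moreover $0\le B\le C$, and $B\ge c$ at the heavy positions.

\medskip\noindent\emph{Step 3: regularity.}
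Let all $|x_v|=1$, let $\chi=\chi_x$ and let $\varepsilon=\av{1_{\rm heavy}|1-\chi|^2}$. We have
$$1-\Re\av\chi-\Re\av{R\chi}=\tfrac12\av{B|1-\chi|^2}\ge c\varepsilon.$$
So \eqref{eq:reg} will follow once we show that $\av{|1-\chi|^2}\le C\varepsilon$.

Two parallel slices $i_k=i$ and $i_k=i'$ are both heavy at a proportion at least $\delta$ of the values $j$ of the other indices. For each such $j$,
$$|x_{k,i}-x_{k,i'}|^2\le2|1-\chi(i,j)|^2+2|1-\chi(i',j)|^2.$$
Averaging over $i,i',j$ gives $2\delta\Var x_k\le4\varepsilon$. Therefore
$$\Var\chi=1-\prod_k(1-\Var x_k)\le2d\varepsilon/\delta.$$
At least half of all positions are heavy, so $\frac12|1-\av\chi|^2\le2\varepsilon+2\Var\chi$. Thus $\av{|1-\chi|^2}=|1-\av\chi|^2+\Var\chi\le C\varepsilon$.

\medskip
Every $A_t$ with $0\le t\le1$ satisfies the same hypothesis as $A$. The corresponding minimum points are bounded and unique, so they depend continuously on $t$, and $\lambda_0=0$.
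\end{proof}

For complex matrices convexity is not available. We replace it by an inequality in $L^2$, which is where the constant $1/\sqrt2$ enters.

\begin{lem}\label{le5.3}
For every $0\le\eta<1/\sqrt2$ there is $K=K(\eta)$ such that every complex matrix $A$ with $\|A-J\|\le\eta$ is $K$-scalable.
\end{lem}

\begin{proof}
Suppose that $\lambda_t\in\Lambda$ is a continuous path on $[0,t_0]$, where $0\le t_0\le1$, such that $\lambda_0=0$ and $A_te^{\lambda_t}$ is balanced. We show that $\|\lambda_t\|\le K$ and that $A_te^{\lambda_t}$ is $K$-regular, with $K$ depending only on $\eta$. Lemma \ref{le5.1} then extends the path by a step of fixed length, and finitely many steps lead from $t_0=0$ to $t_0=1$.

Write the entries of $e^{\lambda_t}$ as $u_iv_j$, with $u$ and $v$ continuous in $t$, and let $A_te^{\lambda_t}=J+R$. Put
$$U=\av u,\quad V=\av v,\quad u'=u-U,\quad v'=v-V,\quad\alpha=\|u'\|_2,\quad\beta=\|v'\|_2,$$
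$$D=\|e^{\lambda_t}\|_2^2=(|U|^2+\alpha^2)(|V|^2+\beta^2).$$
(In this proof $U$ and $V$ are numbers.) Since $1=\av{A_te^{\lambda_t}}$ and $\|A_t\|\le2$, we have $\sqrt D\ge1/2$. The four terms on the right side of
$$(A_t-J)e^{\lambda_t}=(1-UV)-Vu'_i-Uv'_j+(R_{ij}-u'_iv'_j)$$
are mutually orthogonal. Hence
$$|1-UV|^2+|V|^2\alpha^2+|U|^2\beta^2+\|R-u'v'\|_2^2\le\eta^2D.$$
Let $\sigma=1-2\eta^2>0$ and $E=|1-UV|+\|R-u'v'\|_2$. Doubling the last inequality, we get
\begin{equation}\label{eq:barrier}
E^2+\sigma D\le D-2|V|^2\alpha^2-2|U|^2\beta^2=(|U|^2-\alpha^2)(|V|^2-\beta^2).
\end{equation}
So neither factor on the right vanishes anywhere along the path. Both are positive at $t=0$, and therefore
\begin{equation}\label{eq:small}
\alpha<|U|\quad\text{and}\quad\beta<|V|\quad\text{for all }t.
\end{equation}

The right side of \eqref{eq:barrier} is at most $(|UV|-\alpha\beta)^2$, and $0<|UV|-\alpha\beta\le\sqrt D$. It follows that $E\le|UV|-\alpha\beta-\sigma\sqrt D/2$, whence
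$$\|R\|_2\le\alpha\beta+E-|1-UV|\le|UV|-|1-UV|-\sigma/4\le1-\sigma/4.$$
Let $x_1,x_2$ be functions on $[m]$ of modulus $1$, and put $a=|\av{x_1}|$ and $b=|\av{x_2}|$. Since $R$ is centered,
$$|\av{R\chi_x}|\le\|R\|_2\sqrt{(1-a^2)(1-b^2)}\le\|R\|_2(1-ab)\le\left(1-\frac\sigma4\right)\bigl(1-\Re\av{\chi_x}\bigr).$$
This is \eqref{eq:reg} for any $K\ge4/\sigma$.

It remains to bound $\lambda_t$, which also bounds $R$. The $i$-th row of $J+R$ has average $1$, so by the Cauchy--Schwarz inequality and \eqref{eq:small},
$$|u_i^{-1}-V|\le\eta\|v\|_2\le\sqrt2\,\eta|V|.$$
Thus $u_iV$ lies in the set $\{z:|z^{-1}-1|\le\sqrt2\,\eta\}$, which is a closed disc inside the open right half-plane. The same holds for $v_jU$ and, by convexity, for $UV$. By continuity in $t$,
$$\lambda_t(i,j)=\ln(u_iV)+\ln(v_jU)-\ln(UV)$$
with principal logarithms. This is bounded in terms of $\eta$.
\end{proof}

\subsection{Proofs of Theorems \ref{th1.2} and \ref{th1.3}}\label{sub5.1}
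By Lemmas \ref{le5.1}--\ref{le5.3}, there is $\lambda\in\Lambda$ such that $Ze^\lambda$ is $2K$-regular, with $K$ independent of $n$. By Theorem \ref{th3.1} and \eqref{eq:scale}, we have $h(Z)\ne0$ for large $n$. The argument covers hafnians too, so it proves the statements about zeros in Theorems \ref{th2.1} and \ref{th2.2}.

Suppose that $n<n_0$ and that all entries of $Z$ are within $\tau$ of $[\delta,1]$. If $n_0\arcsin(\tau/\delta)<\pi/2$, every term of the permanent or hafnian has a positive real part. So in this case no restriction on $n$ is needed. \qed

\subsection{Proof of Theorem \ref{th2.3}}
Let $A$ be the adjacency tensor of $\HH$, with zeros at the positions that have a repeated index. Let $B=Ae^\lambda$ be the real scaling of Lemma \ref{le5.2}. Then
$$P_B(x)=\sum_ew_ex^e,\qquad\text{where}\qquad w_e=\frac{(d-1)!}{m^{d-1}}\,e^{\lambda_e}\ \text{ for the edges $e$ of $\HH$}.$$
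Since $B$ is balanced, $w$ is a fractional perfect matching. For every fractional perfect matching $w'$ we have $\sum w'_e=n$ and $\sum w'_e\lambda_e=n\av\lambda$. So $\sum w'_e\ln w_e$ does not depend on $w'$. By Gibbs' inequality, $w$ is the unique maximizer of the entropy, and
$$\ent\HH=n\ln\frac{m^{d-1}}{(d-1)!}-n\av\lambda.$$
Since $\HAF J=m!/(n!\,d!^n)$, formula \eqref{eq:scale} and Stirling's formula give
$$\HAF A=\frac{m!/m^m}{n!/n^n}\,e^{\ent\HH}h(B)=\bigl(1+O(1/n)\bigr)\sqrt d\,e^{\ent\HH-(d-1)n}h(B).$$
Finally, $I+M=\Sigma-\frac{d-1}m\one\one^T$ and $\Sigma\one=d\one$, so $\det(I+M)=d^{-1}\det\Sigma$. Now apply Theorem \ref{th3.1}. \qed

\section{Proofs of Theorems \ref{th1.1}, \ref{th1.4}, \ref{th2.1} and \ref{th2.2}}\label{sec6}

We prove the approximation statements of all four theorems together. In each of them, for large $n$, a tensor $A\in\UU_n$ lies within $\tau$ of a $K$-scalable tensor $A^*$, and we are free to decrease $\tau$. In the setting of Theorem \ref{th1.4} we take $A^*=A$.

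\subsection{The polynomial}
This step is the interpolation method of \cite{Ba17}. Take $\tau$ to be at most half of its value in Section \ref{sub5.1}; in the setting of Theorem \ref{th1.4}, apply Section \ref{sub5.1} with a slightly larger $\eta$. Then there is a fixed bounded convex neighborhood $\Omega$ of $[0,1]$ such that $h(J+z(A-J))\ne0$ for all $z\in\Omega$ and $A\in\UU_n$, provided $n\ge n_0$. Let $\phi$ map the unit disc conformally onto $\Omega$, with $\phi(0)=0$, and let
$$f(w)=\ln h\bigl(J+\phi(w)(A-J)\bigr)=\sum_{k\ge1}f_k(A)w^k.$$
The coefficient $f_k$ is a polynomial of degree at most $k$ in the entries of $A$. Since $|h(Z)|\le\|Z\|^n$, we have $\Re f\le Cn$, and Carath\'eodory's inequality gives $|f_k(A)|\le2Cn$. Let $w_0=\phi^{-1}(1)$. Then
$$\Bigl|\ln h(A)-\sum_{k\le s}f_k(A)w_0^k\Bigr|\le\frac{2Cn|w_0|^{s+1}}{1-|w_0|}.$$
This is at most $\epsilon$ for some $s=O(\ln n-\ln\epsilon)$. Adding the constant $\ln\PER J$ or $\ln\HAF J$ gives $p$. \qed

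\subsection{The algorithm}
Let $c_2>0$ be a small constant and $n_0$ a large one. If $n<n_0$ or $\epsilon<e^{-c_2n}$, we compute the answer exactly, by recursion over the subsets of $V$. This takes time $2^{dn}L^{O(1)}$, which meets the stated bounds. From now on $n\ge n_0$ and $\epsilon\ge e^{-c_2n}$.

\medskip\noindent\emph{Scaling.}
Let $\lambda^*_t$ be the path belonging to $A^*$; the algorithm does not need to know it. By its continuity and the uniqueness in Lemma \ref{le5.1}, this path is $C$-Lipschitz. The same lemma gives a zero $\lambda_t$ of $\Phi_{A_t}$ within $C\tau$ of $\lambda^*_t$. In a ball of fixed radius around $\lambda^*_t$, the derivative of $\Phi_{A_t}$ has a bounded inverse and the second derivative is bounded. Hence there is a constant $r'>0$ such that, for all sufficiently small $\tau$, Newton's method converges to $\lambda_t$ from every point within $r'$ of $\lambda^*_t$, at least halving the error at each iteration.

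We start from $\lambda_0=0$ and increase $t$ to $1$ in a bounded number of equal steps. The output of each step is the starting point of the next. Each iteration solves a linear system in at most $N$ unknowns. It can be rounded to $O(\ln(n/\epsilon))$ binary digits, because the errors contract. We obtain $\lambda_1$ within $c\epsilon/n$, where $c$ is as small a constant as we wish. This determines the factor $e^{-n\av{\lambda_1}}$ in \eqref{eq:scale} with sufficient relative accuracy.

Let $Ae^{\lambda_1}=J+R$, a $2K$-regular tensor. Applying $I-\Pi$ to a rational approximation of it gives a centered rational tensor $\tilde R$ with $\|\tilde R-R\|\le c\epsilon$. By Lemma \ref{le4.1}, the balanced tensors in a ball of fixed radius around $J+R$ are $4K$-regular. By Theorem \ref{th3.1}, we have $c\le|h|\le C$ on this ball. Cauchy's estimate then gives $|h(J+\tilde R)-h(J+R)|\le C\|\tilde R-R\|$. So it suffices to find $h(J+\tilde R)$ within an additive error $\epsilon'=c\epsilon$.

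\medskip\noindent\emph{Truncation.}
Let $C_2$ be the constant $C$ of \eqref{eq:exp} for $4K$-regular tensors. Let $s\ge1$ be the least integer with $(C_2s/n)^{s/3}\le\epsilon'/4$, and put $k=s-1$. Given any constant $c_3>0$, we can choose $c_2$ and $n_0$ so that $s\le c_3n$ and so that the term $e^{-cn}$ in \eqref{eq:exp} is at most $\epsilon'/4$. It remains to compute $H_0+\dots+H_k$ at $\tilde R$ within $\epsilon'/2$.

By Lemma \ref{le4.1}, for a small constant $a>0$ the matrix $X=I-a(I+M)$ has operator norm at most $1-c$. We obtain $H_0$ from the geometrically convergent series
$$\ln\det(I+M)=-N\ln a-\sum_{j\ge1}\frac{\tr X^j}j.$$
The ratios $H_j/H_0$ lie in $\mathbb Q(i)$, and we compute them exactly from \eqref{eq:H}, working modulo $u^{k+1}$. The identities
$$\frac{\det(I+(1+u)M)}{\det(I+M)}=\det(I+u\Gamma),\qquad\bigl(I+(1+u)M\bigr)^{-1}=(I-\Gamma)(I+u\Gamma)^{-1}$$
give the determinant factor and the operator $\DD$ for $(1+u)\tilde R$ as series in $u$. We find the homogeneous components $F_j$ of $F$, for $j\le2k$, from the recurrence
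$$jF_j=\sum_{i=1}^ji\,(\ln F)_i\,F_{j-i},$$
and then apply $\DD$ repeatedly. The operator $\DD$ has $O(N^2)$ terms, and $\ln F$ has $O(n^d+Nk)$ terms of degree at most $2k$. Since $L\ge n^d$, the number of arithmetic operations is at most $CL^{O(1)}$ times the number $\binom{2N+2k}{2k}$ of monomials involved.

The entries of $\tilde R$ and $\Gamma$ have a common denominator with $CL^{O(1)}$ digits. The computation forms polynomials of degree $O(n)$ in them and divides only by integers of size $O(n)$. So all numbers have $CL^{O(1)}$ digits.

Finally, if $k\ge1$ and $c_3$ is small enough, then
$$\binom{2N+2k}{2k}\le\left(\frac{2edn}k\right)^{2k}\le\left(\frac n{C_2k}\right)^{7k/3}\le\left(\frac4{\epsilon'}\right)^7,$$
where the last inequality holds by the minimality of $s$. The total time is therefore at most $CL^{O(1)}\epsilon^{-7}$, with an absolute exponent of $L$. \qed

\section{Concluding remarks}\label{sec7}

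\subsection{The radius $1/\sqrt2$}
The following variant of the examples in \cite{Ba17} shows that Theorem \ref{th1.3} is sharp. Let $n$ be even and let $z_j=(1\pm i)/2$, with each sign taken $n/2$ times. Consider the matrix whose first row is $(\bar z_1,\dots,\bar z_n)$ and whose other rows all equal $(z_1,\dots,z_n)$. Its entries are at distance $1/\sqrt2$ from $1$, and its permanent is
$$(n-1)!\,\prod_jz_j\sum_j\frac{\bar z_j}{z_j}=0.$$

The radius cannot be increased for hafnians either. Take the $2n\times2n$ matrix with entries $a$ in the two diagonal $n\times n$ blocks and $b$ elsewhere. Its hafnian is
$$\sum_{k+2j=n}\frac{n!^2\,b^ka^{2j}}{k!\,j!^2\,4^j}=\frac{n!}\pi\int_0^\pi(b+a\cos\phi)^n\,d\phi.$$
For $b=e^{-i\pi/4}x$ and $a=e^{i\pi/4}\sqrt{1-x^2}$, this is a multiple of the $n$-th Legendre polynomial at $x$, by Laplace's integral. These polynomials have zeros tending to $1/\sqrt2$, and the corresponding $a$ and $b$ tend to $(1\pm i)/2$.

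\subsection{Small matrices}
The $3\times3$ matrix with $a$ on the diagonal and $b$ elsewhere has permanent $a^3+3ab^2+2b^3$. It vanishes when $a/b$ is the root $t\approx0.298+1.807i$ of $t^3+3t+2$. One can solve $a=tb$ with
$$|a-1|=|b-1|=\frac{|t-1|}{|t|+1}\approx0.685<\frac1{\sqrt2}.$$
So the best radius valid for all $n$ at once is strictly smaller than the limiting radius $1/\sqrt2$. We have not determined it.

\subsection{The density $1/2$}
The constant $1/2$ in the definition of a $\delta$-dense tensor cannot be lowered in Theorem \ref{th1.2}, because of the usual parity obstruction. Choose sets $S_1,\dots,S_d\subset[n]$ whose sizes are within $1$ of $n/2$ and have an odd sum. Let $a_{i_1\dots i_d}$ be $1$ if $i_k\in S_k$ for an even number of $k$, and $0$ otherwise. Each line contains at least $n/2-1$ ones, and $\PER A=0$.

\subsection{Dependence on the parameters}
Our constants $n_0$ and $\gamma$ are very large, because Lemma \ref{le4.2} uses a regularity partition. A bound $|h(B)|\le\exp(n^{1-c})$ proved without such a partition would be a first step towards letting $\delta$ decrease with $n$ at a useful rate. The results above give no deterministic approximation scheme for the permanent of an arbitrary non-negative matrix. We also do not know the optimal radius in the analogue of Theorem \ref{th1.3} for $d\ge3$.

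\end{document}
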